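\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\DC}{DC}
\DeclareMathOperator{\Id}{Id}

\title[Gibbs measures as Lipschitz images]{Mixing Gibbs measures are Lipschitz images of the Gaussian measure}
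\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; secondary 82B20, 49Q22, 60E15}
\keywords{continuous spins, decay of correlations, logarithmic Sobolev inequality, Lipschitz transport, heat flow}

\begin{document}

\begin{abstract}
For lattice systems of unbounded spins, decay of correlations is known to give a logarithmic Sobolev inequality (LSI) uniformly in the volume. We show that it gives much more: the Gibbs measure is the image of a standard Gaussian measure under a map whose Lipschitz constant does not depend on the volume. In fact, when required uniformly in the boundary values, decay of correlations, the Poincar\'e inequality, the LSI and the existence of such a map are all equivalent. This holds on arbitrary graphs, for vector spins, and for many-body interactions that are merely summable. The Gaussian isoperimetric inequality and a comparison of all eigenvalues of the dynamics follow. On $\Z^d$ the hypothesis has to be checked on one length scale only. As an application, we represent the infinite-volume Gibbs measure as a Lipschitz image of white noise.
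\end{abstract}

\maketitle

\section{Introduction and main results}

We study unbounded continuous spins $x_i\in\R^n$ attached to the sites of a finite set $\Lambda$, on which no geometry is assumed. The Hamiltonian is
\begin{equation}\label{e_H}
 H(x)=\sum_{i\in\Lambda}\psi_i(x_i)+W(x).
\end{equation}
The functions $\psi_i$ and $W$ are smooth, and each partial derivative of $W$ of order at least two is bounded. These bounds serve only to differentiate under integral signs. We make two quantitative assumptions.
\begin{itemize}
\item The interaction is summable. That is, there is a symmetric matrix $\kappa$ with zero diagonal such that, in operator norm,
\begin{equation}\label{e_A1}
 |\nabla_i\nabla_jH(x)|\le\kappa_{ij}\quad(i\ne j),\qquad \sum_j\kappa_{ij}\le\bar\kappa .
\end{equation}
\item The single-site terms dominate at large distances. That is, there are $\delta>0$ and $b\ge0$ such that, with $m_i=\delta+\sum_j\kappa_{ij}$,
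\begin{equation}\label{e_A2}
 (\nabla_iH(x)-\nabla_iH(x'))\cdot(x_i-x_i')\ge m_i|x_i-x_i'|^2-b|x_i-x_i'|
\end{equation}
whenever $x$ and $x'$ differ only at $i$.
\end{itemize}
Neither assumption requires the interaction to be weak. For example, $\psi_i(x_i)=|x_i|^4-a|x_i|^2+h_i\cdot x_i$ can be combined with any $W$ that satisfies \eqref{e_A1} and has uniformly bounded $\nabla_i\nabla_iW$. The assumptions also cover the setting of \cite{Men13}, which we call the \emph{quadratic case}:
\begin{equation}\label{e_quad}
\begin{gathered}
 n=1,\qquad W(x)=\frac12\sum_{i,j}M_{ij}x_ix_j,\qquad \kappa_{ij}=|M_{ij}|\ \ (i\neq j),\\
 M_{ij}=M_{ji},\quad M_{ii}\ge m_i,\qquad \psi_i=\psi_i^c+\psi_i^b,\quad(\psi_i^c)''\ge0,\quad|(\psi_i^b)'|\le b/2 .
\end{gathered}
\end{equation}
External fields and frozen spins outside $\Lambda$ can be absorbed into $\psi_i^c$.

\begin{notation}
We write $x^S=(x_i)_{i\in S}$ and $[x]=(|x_i|)_{i\in\Lambda}\in\R^\Lambda$. The vector with all entries one is $\one$. Inequalities between vectors are meant entrywise.
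\end{notation}

The matrix $\cM=\operatorname{diag}(m_i)-\kappa$ satisfies $\cM\one=\delta\one$ and $p\cdot\cM p\ge\delta|p|^2$. By \eqref{e_A1} and \eqref{e_A2}, any two configurations with difference $u=x-x'$ obey
\begin{equation}\label{e_basic}
 (\nabla_iH(x)-\nabla_iH(x'))\cdot u_i\ge|u_i|\,\big((\cM[u])_i-b\big).
\end{equation}
Summing over $i$ with $x'=0$ shows that $H(x)-\frac\delta4|x|^2$ is bounded below.

\begin{definition}[Finite-volume Gibbs measures]
We fix a partition of $\Lambda$ into \emph{blocks} of at most $q$ sites and call a union of blocks \emph{regular}. For a regular set $A$ and boundary values $\omega=x^{\Lambda\setminus A}$ we put
\[
 \mu_A(dx^A)=\mu_A(dx^A|\,\omega)=\frac1Z\,e^{-H(x^A,\omega)}\,dx^A .
\]
\end{definition}
On a first reading one may take $q=1$. Larger blocks allow us to ignore irregularly shaped sets, as advocated by Martinelli \& Olivieri \cite{MO94}.

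\begin{definition}[LSI and PI]
A probability measure $\mu$ on a Euclidean space satisfies the logarithmic Sobolev inequality (LSI), respectively the Poincar\'e inequality (PI), with constant $\varrho>0$ if for all smooth $f$
\[
 \int f^2\log\frac{f^2}{\int f^2d\mu}\,d\mu\le\frac2\varrho\int|\nabla f|^2d\mu,
 \quad\text{resp.}\quad
 \var_\mu(f)\le\frac1\varrho\int|\nabla f|^2d\mu .
\]
\end{definition}

\begin{definition}[Lipschitz image]
We call $\mu$ a \emph{$K$-Lipschitz image of the Gaussian} if $\mu=T_*\gamma$, where $\gamma$ is the standard Gaussian measure on the same space and $T$ is $K$-Lipschitz.
\end{definition}

By Gross' inequality \cite{Gro75}, such an image satisfies the LSI with constant $K^{-2}$, and the LSI implies the PI. In general neither implication can be reversed, even on the real line. A Lipschitz map transfers far more than the LSI, including isoperimetry and the whole spectrum of the dynamics (see Corollary~\ref{p_cons}).

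For Gibbs measures, the link between decay of correlations, the PI and the LSI goes back to Stroock \& Zegarlinski \cite{SZ92}. It was extended to infinite range in \cite{Lar95}, and to unbounded spins in \cite{Zeg96,BH99,Yos01,OR07}. For discrete spins on general graphs of bounded degree see \cite{CLV21}. For unbounded spins with interaction of infinite range, the following is known.

\begin{theorem}[{\cite[Theorem 1.7]{Men13}, \cite[Theorem 2.9]{HM16}}]\label{p_old}
Consider the quadratic case with $\Lambda\subset\Z^d$, $q=1$ and uniformly bounded $\psi_i^b$. If $|M_{ij}|$ and $|\cov_{\mu_A}(x_i,x_j)|$ are $O(|i-j|^{-d-\alpha})$ for some $\alpha>0$, uniformly in $A$ and $\omega$, then the $\mu_A$ satisfy a uniform LSI. If $|M_{ij}|=O(|i-j|^{-2d-\alpha})$, then such a decay of correlations, the uniform PI and the uniform LSI are equivalent.
\end{theorem}

Lipschitz maps have so far required hypotheses of a different kind. Caffarelli's theorem \cite{Caf00} needs a uniformly convex Hamiltonian. The heat flow map of Kim \& Milman \cite{KM12} has been used to treat various perturbations of that case \cite{MS23,FMS24,BP24,CE25}. These results depend on global norms of the perturbation, such as its Lipschitz constant, and for a spin system those norms grow with the volume. Shenfeld \cite{She24} obtained volume-independent maps from the multiscale Bakry--\'Emery criterion (see \cite{BBD24}). That criterion asks for covariance bounds in \emph{every} external field and along a whole family of auxiliary Hamiltonians, which a mixing condition does not provide. One consequence of Lipschitz transport, the Gaussian isoperimetric inequality, was derived for certain spin systems by semigroup methods in \cite{Fou00,Zeg01}.

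We prove that mixing alone produces the map. The appropriate notion of mixing concerns the forces exerted on the boundary spins.

\begin{definition}[Decay of correlations]\label{d_DC}
Let $\Lambda'$ be regular. We say that $\DC(\sigma,\eps)$ holds in $\Lambda'$ if there is a symmetric matrix $\Gamma=(\Gamma_{ij})_{i,j\in\Lambda}$, with nonnegative entries and row sums at most $\sigma$, such that
\begin{equation}\label{e_DC}
 |\cov_{\mu_A}(u\cdot\nabla H,\,v\cdot\nabla H)|\le[u]\cdot\Gamma[v]+\eps|u||v|
\end{equation}
for all regular $A\subset\Lambda'$, all boundary values, and all $u,v\in(\R^n)^\Lambda$ that vanish on $A$.
\end{definition}

The admissible size of $\eps$ is explicit. For $s,t\ge0$ let
\begin{equation}\label{e_r}
\begin{gathered}
 \Theta(s)=1+2se^{s^2/8},\qquad b_*=\sqrt q\,b\Big(1+\frac{\bar\kappa}\delta\Big),\\
 r(t)=\frac{\delta+t}{\Theta(b_*/\sqrt{\delta+t})},\qquad r_0=r(0).
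\end{gathered}
\end{equation}
Our main result is the following.

\begin{theorem}[Mixing is equivalent to Lipschitz transport]\label{p_main}
Assume \eqref{e_A1} and \eqref{e_A2}. Consider the following statements, where (ii)--(iv) refer to all regular $A$ and all boundary values.
\begin{enumerate}
\item[(i)] $\DC(\sigma,r_0/8)$ holds in $\Lambda$.
\item[(ii)] $\mu_A$ satisfies the PI with constant $\varrho$.
\item[(iii)] $\mu_A$ satisfies the LSI with constant $\varrho'$.
\item[(iv)] $\mu_A$ is a $K$-Lipschitz image of the Gaussian.
\end{enumerate}
Each of them implies the others, with constants that depend only on the constant in the assumed statement and on $\delta,b,\bar\kappa,q$. In particular, they do not depend on $|\Lambda|$ or $n$.

Moreover, the maps $T_A(\cdot,\omega)$ in (iv) can be chosen such that
\begin{equation}\label{e_joint}
 |T_A(g,\omega)-T_A(g',\omega')|\le K\big(|g-g'|+|\omega-\omega'|\big).
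\end{equation}
If in addition $\nabla^2H\le\beta\Id$, then $T_A(\cdot,\omega)$ is a bijection, and its inverse is Lipschitz with a constant that depends only on $\beta$ and the quantities above.
\end{theorem}

Theorem~\ref{p_main} goes beyond Theorem~\ref{p_old} in two respects. The main one is the conclusion (iv). To our knowledge it is new even for nearest-neighbor interaction on $\Z^2$. It means that the only uniform-in-boundary spectral gaps in this class are those inherited from a Gaussian by a change of variables. Secondly, the lattice, the decay rates and the quadratic form of the interaction have all disappeared from the hypotheses. The extension of Theorem~\ref{p_old} to many-body interactions was asked for in \cite{HM16}. In the quadratic case, (i) reduces to a bound on spin-spin correlations.

\begin{corollary}\label{p_quad}
In the quadratic case, suppose that $|\cov_{\mu_A}(x_i,x_j)|\le G_{ij}$ for all regular $A$, all $\omega$ and all $i\ne j$ in $A$, where $G$ is symmetric with nonnegative entries and row sums at most $\bar G$. Then (i)--(iv) hold with constants depending only on $\bar G,\delta,b,\bar\kappa,q$.
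\end{corollary}

By \cite[Theorem 1.4]{MN14}, this applies at every temperature to the one-dimensional systems of Theorem~\ref{p_old} with $|M_{ij}|=O(|i-j|^{-2-\alpha})$. We list some standard consequences of (iv).

\begin{corollary}\label{p_cons}
Under any of (i)--(iv), each $\mu=\mu_A$ has these properties.
\begin{enumerate}
\item[(a)] If $E_s$ is the closed $s$-neighborhood of a Borel set $E$ and $\Phi$ is the normal distribution function, then $\mu(E_s)\ge\Phi\big(\Phi^{-1}(\mu(E))+s/K\big)$.
\item[(b)] For every $k$, the $k$-th eigenvalue of $-\Delta+\nabla H\cdot\nabla$ in $L^2(\mu)$ is at least $K^{-2}$ times the $k$-th eigenvalue of the Ornstein--Uhlenbeck operator in the same dimension.
\item[(c)] For $p\ge1$ and every smooth Lipschitz $f$ with values in a finite-dimensional normed space,
\[
 \int\Big\|f-\int f\,d\mu\Big\|^pd\mu\le\Big(\frac{\pi K}2\Big)^p\iint\|\nabla f(x)\,g\|^p\,\gamma(dg)\,\mu(dx).
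\]
\end{enumerate}
\end{corollary}

We now describe the proof of Theorem~\ref{p_main}. Running the heat flow on all spins at once would expose the system to arbitrary fields, in which it need not mix. We therefore split the sites into a bounded number of sparse classes and transport one class at a time, in the triangular manner of Knothe \cite{Kno57}. Classes already treated act as boundary values, and later classes are integrated out. The use of sparse marginals comes from Otto \& Reznikoff \cite{OR07}. The key observation is that such a marginal is so weakly coupled that it keeps its spectral gap in every field and under every added mass (Lemma~\ref{p_tilt}). This is precisely what the heat flow needs (Lemma~\ref{p_flow}).

The second ingredient replaces the lattice geometry. On a general graph we do not try to derive summable correlations from the PI. Instead, we split a covariance into a short-time part and a long-time part. The first is dominated by one fixed summable matrix, and the second is small in operator norm (Proposition~\ref{p_PI_DC}). Only the fixed matrix has to be made sparse, so one choice of classes works for all configurations.

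Condition (i) involves sets of all sizes. In \cite[Section 1]{Men13} it was left open whether a condition on one large box, as in \cite{MO94}, would suffice. It does. Let $\Lambda\subset\Z^d$, and let the blocks be the sets $\Lambda\cap(\ell k+[0,\ell)^d)$, $k\in\Z^d$. For a multiple $L$ of $\ell$, we call the sets $\Lambda\cap(\ell k+[0,L)^d)$ the \emph{$L$-cells}.

\begin{theorem}[Finite-size criterion]\label{p_fs}
Assume \eqref{e_A1} and \eqref{e_A2} with $\kappa_{ij}\le J(i-j)$, where $J\ge 0$ is even and $\sum_kJ(k)=\bar\kappa$. For every $\sigma$ there is $L_0=L_0(\sigma,\delta,b,d,\ell,J)$ with the following property. If for one $L\ge L_0$ the condition $\DC(\sigma,r_0/8)$ holds in each $L$-cell, then (i)--(iv) hold in $\Lambda$, with constants depending only on $\sigma,\delta,b,d,\ell,J$.
\end{theorem}

We end with an application to infinite volume. Consider the quadratic case on a countable set $\mathbb L$, with $q=1$. A \emph{tempered Gibbs measure} is a probability measure $\mu$ on $\R^{\mathbb L}$ with $\sup_i\int|x_i|\,d\mu<\infty$ whose conditional law on each finite set $A$ is $\mu_A(\cdot\,|\,x^{\mathbb L\setminus A})$.

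\begin{theorem}[The infinite-volume Gibbs measure]\label{p_inf}
Suppose that $\sup_i|\psi_i'(0)|<\infty$, and that the covariance bound of Corollary~\ref{p_quad} holds for all finite $A\subset\mathbb L$ and all finitely supported $\omega$. Then there is exactly one tempered Gibbs measure. It is the law of $T(g)$, where the $g_i$ are independent standard Gaussians and $T$ is defined on a set of full measure, on which
\[
 |T_i(g)-T_i(g')|\le\sum_j\cK_{ij}|g_j-g_j'| .
\]
The matrix $\cK$ has bounded row and column sums, so $T$ is Lipschitz for every $\ell^p$-distance, $1\le p\le\infty$.
\end{theorem}

\begin{remark}
Our constants are poor. Starting from (ii), the bound on $K$ is doubly exponential in $\varrho^{-1}\log\varrho^{-1}$ for small $\varrho$. The proof also relies on uniformity in the boundary values. We do not know whether an LSI for a single infinite-volume measure already yields a Lipschitz map.
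\end{remark}

The rest of the article is organized as follows.
\begin{itemize}
\item Section~\ref{s_cov} derives decay of correlations from the PI.
\item Section~\ref{s_map} constructs the map and proves Theorem~\ref{p_main} and its corollaries.
\item Section~\ref{s_fs} proves Theorem~\ref{p_fs}.
\item Appendix~\ref{s_inf} proves Theorem~\ref{p_inf}.
\item Appendix~\ref{s_PI} contains two known criteria for the PI.
\end{itemize}

\section{From the Poincar\'e inequality to decay of correlations}\label{s_cov}

The goal of this section is the implication (ii)$\Rightarrow$(i).

\begin{proposition}\label{p_PI_DC}
If (ii) holds, then for every $\tau>0$ the condition $\DC\big(\bar\kappa e^{2\bar\kappa\tau},\ \bar\kappa^2\varrho^{-1}e^{-2\varrho\tau}\big)$ holds in $\Lambda$.
\end{proposition}

We need some general facts. Let $\nu=Z^{-1}e^{-V}dx$ be a probability measure with finite second moment on a finite product of Euclidean spaces $E_k$, with $V$ smooth. Put $\cL_k=\Delta_k-\nabla_kV\cdot\nabla_k$ and $\cL=\sum_k\cL_k$. The operator $\cL$ is essentially self-adjoint on $C_c^\infty$ \cite[Proposition 3.2.1]{BGL14}. We write $P_t=e^{t\cL}$, and $\cD(f)$ for the vector with entries $\cD_k(f)=\|\nabla_kf\|_{L^2(\nu)}$.

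For $f\in C_c^\infty$ and $k\ne l$, two integrations by parts give
\begin{equation}\label{e_off}
\begin{split}
 \int\cL_kf\,\cL_lf\,d\nu&=\int\big(|\nabla_k\nabla_lf|_{\mathrm{HS}}^2+\nabla_kf\cdot\nabla_k\nabla_lV\,\nabla_lf\big)\,d\nu\\
 &\ge\int\nabla_kf\cdot\nabla_k\nabla_lV\,\nabla_lf\,d\nu .
\end{split}
\end{equation}
Suppose that the conditional measures of $\nu$ on $E_k$ satisfy the PI with constant $r$. Let $\bar f$ be the conditional mean of $f$ in the $k$-th variable. Then $\cD_k(f)^2=-\int(f-\bar f)\cL_kf\,d\nu$, and Cauchy--Schwarz gives
\begin{equation}\label{e_diag}
 \int(\cL_kf)^2d\nu\ge r\,\cD_k(f)^2 .
\end{equation}
With $r=0$ this holds without any assumption.

The next lemma is a time-dependent form of the directional estimates in \cite{OR07,Men14}.

\begin{lemma}\label{p_prop}
Let $B$ be symmetric with zero diagonal and $|\nabla_k\nabla_lV|\le B_{kl}$ for $k\ne l$. Assume \eqref{e_diag} for all $k$ with some $r\ge0$. Then for Lipschitz functions $f,h$ and $\tau>0$,
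\[
 |\cov_\nu(f,h)|\le2\int_0^\tau\cD(f)\cdot e^{2t(B-r)}\cD(h)\,dt+|\cov_\nu(P_\tau f,P_\tau h)| .
\]
\end{lemma}

\begin{proof}
By \eqref{e_off} and \eqref{e_diag}, every $f\in C_c^\infty$ satisfies
\begin{equation}\label{e_dir}
 \int\cL_kf\,\cL f\,d\nu\ge\cD_k(f)\big(r\cD_k(f)-(B\cD(f))_k\big).
\end{equation}
From \eqref{e_off} we also get $\sum_k\|\cL_kf\|_2^2\le\|\cL f\|_2^2+\cD(f)\cdot B\cD(f)$. Hence $\cL_k$ extends continuously to the domain of $\cL$, and \eqref{e_dir} holds on that domain.

Now let $f$ be Lipschitz, $f_t=P_tf$ and $p(t)=\cD(f_t)$. As a curve in $H^1(\nu)$, $f_t$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$. For $t>0$ it lies in the domain of $\cL$, so
\[
 \frac12\frac d{dt}p_k^2=\int\nabla_kf_t\cdot\nabla_k\cL f_t\,d\nu=-\int\cL_kf_t\,\cL f_t\,d\nu\le p_k\big((Bp)_k-rp_k\big).
\]
The function $p_k$ is locally Lipschitz on $(0,\infty)$, and its derivative vanishes at any zero where it exists. Thus $\dot p\le(B-r)p$ almost everywhere. The matrices $e^{t(B-r)}$ have nonnegative entries, so $p(t)\le e^{t(B-r)}\cD(f)$. We insert this bound and the corresponding one for $h$ into the identity
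\[
 \cov_\nu(f,h)=2\int_0^\tau\!\!\int\nabla P_tf\cdot\nabla P_th\,d\nu\,dt+\cov_\nu(P_\tau f,P_\tau h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_PI_DC}]
Let $u,v$ vanish on $A$. We regard $f=u\cdot\nabla H$ and $h=v\cdot\nabla H$ as functions of $x^A$. By \eqref{e_A1}, $|\nabla_kf|\le(\kappa[u])_k$ for $k\in A$, and similarly for $h$. We apply Lemma~\ref{p_prop} to $\nu=\mu_A$, with the single sites as factors, $r=0$, and $B$ the restriction of $\kappa$ to $A$. Enlarging $B$ to $\kappa$ only increases the first term, which is therefore at most $[u]\cdot\Gamma[v]$ with
\[
 \Gamma=2\int_0^\tau\kappa\,e^{2t\kappa}\kappa\,dt .
\]
This matrix does not depend on $A$ or $\omega$. It is symmetric, and its row sums are at most $\bar\kappa e^{2\bar\kappa\tau}$. By the PI,
\[
 \var_{\mu_A}(P_\tau f)\le e^{-2\varrho\tau}\var_{\mu_A}(f)\le e^{-2\varrho\tau}\varrho^{-1}\bar\kappa^2|u|^2 ,
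\]
and likewise for $h$. Cauchy--Schwarz now bounds the second term.
\end{proof}

\section{The transport map: proof of Theorem~\ref{p_main}}\label{s_map}

Throughout this section we assume that $\DC(\sigma,\eps)$ holds in a regular set $\Lambda'$, with $\eps\le r_0/8$. We construct $T_A$ for regular $A\subset\Lambda'$.

We begin with the classes. For blocks $Q\ne Q'$ let
\[
 B_{QQ'}=\sum_{i\in Q,\,j\in Q'}(\kappa_{ij}+\Gamma_{ij}),
\]
and let $B_{QQ}=0$. The row sums of $B$ are at most $q(\bar\kappa+\sigma)$. Fix an integer $N\ge\max\{1,4q(\bar\kappa+\sigma)/r_0\}$. Following \cite{Lov66}, we distribute the blocks among $N$ classes so as to minimize the sum of $B_{QQ'}$ over pairs in the same class. Moving one block to another class cannot lower this sum. Hence, for every block $Q$,
\begin{equation}\label{e_pave}
 \sum_{Q'\text{ in the class of }Q}B_{QQ'}\le\frac{q(\bar\kappa+\sigma)}N\le\frac{r_0}4 .
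\end{equation}

For regular $A$ we define the effective Hamiltonian
\[
 \bar H_A(x^{\Lambda\setminus A})=-\log\int e^{-H(x)}\,dx^A .
\]
It is smooth and grows at least quadratically. For $i,j\notin A$,
\begin{equation}\label{e_der}
\begin{gathered}
 \nabla_i\bar H_A=\int\nabla_iH\,d\mu_A,\\
 \nabla_i\nabla_j\bar H_A=\int\nabla_i\nabla_jH\,d\mu_A-\cov_{\mu_A}(\nabla_iH,\nabla_jH).
\end{gathered}
\end{equation}

The proof rests on two lemmas. The first says that the marginal on a class is stable under all Gaussian tilts.

\begin{lemma}\label{p_tilt}
Let $A\subset\Lambda'$ be regular, and let $S$ be a union of blocks of one class, disjoint from $A$. Write $a=x^S$, $z=x^{\Lambda\setminus(A\cup S)}$ and $V(a,z)=\bar H_A(a,z)$. Then $|\nabla_a\nabla_zV|\le C_0:=\bar\kappa+\sigma+\eps$. Moreover, for all $t\ge0$ and all $y,z$, the measure
\begin{equation}\label{e_tilt}
 \nu^z_{t,y}(da)=\frac1Z\exp\Big(-V(a,z)-\frac t2|a|^2+y\cdot a\Big)da
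\end{equation}
satisfies the PI with constant $r(t)-r_0/2$.
\end{lemma}

By \eqref{e_r}, $r(t)\ge r_0$ for all $t$, and $r(t)=t+O(\sqrt t)$ as $t\to\infty$. So there is $C_1=C_1(\delta,b_*)$ with
\begin{equation}\label{e_chi}
 \frac1{r(t)-r_0/2}\le\chi(t):=\frac1{1+t}+\frac{C_1}{(1+t)^{3/2}} .
\end{equation}
The second lemma is the heat flow construction of \cite{KM12}, with a Lipschitz estimate as in \cite{MS23}. We add control of the dependence on the parameter $z$.

\begin{lemma}\label{p_flow}
Let $V(a,z)$ be smooth, with $V\ge c_0|a|^2-c_0'$ for some constants $c_0,c_0'>0$, and with $|\nabla_a\nabla_zV|\le C_0$. Suppose that all measures \eqref{e_tilt} satisfy the PI with constant $1/\chi(t)$. Then there is a map $T$ with $T(\cdot,z)_*\gamma=\nu^z_{0,0}$ and
\[
 |T(g,z)-T(g',z')|\le K_1\big(|g-g'|+|z-z'|\big),
\]
where $K_1=e^{2C_1}\big(1+2(1+C_1)C_0\big)$. If $\nabla_a^2V\le\beta\Id$ with $\beta\ge1$, then also $|T(g,z)-T(g',z)|\ge e^{-2\beta}|g-g'|$.
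\end{lemma}

We prove both lemmas in Section~\ref{s_lemmas}.

\begin{proof}[Proof of Theorem~\ref{p_main}]
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii) were recalled in the introduction. Proposition~\ref{p_PI_DC} with $\tau$ large gives (ii)$\Rightarrow$(i). It remains to construct $T_A$.

Let $S_k$ be the part of $A$ in the $k$-th class, and let $A_k=S_{k+1}\cup\dots\cup S_N$. Under $\mu_A(\cdot\,|\,\omega)$, the law of $x^{S_k}$ given
\[
 z_{k-1}=(\omega,x^{S_1},\dots,x^{S_{k-1}})
\]
has density proportional to $\exp(-\bar H_{A_k}(x^{S_k},z_{k-1}))$. By Lemma~\ref{p_tilt} and \eqref{e_chi}, we may apply Lemma~\ref{p_flow} to $V=\bar H_{A_k}$. Call the resulting map $T_k$; empty classes are skipped. We define $x^A=T_A(g,\omega)$ recursively by
\[
 x^{S_k}=T_k(g^{S_k},z_{k-1}),\qquad k=1,\dots,N.
\]
If $g$ is a standard Gaussian, then $g^{S_k}$ is independent of $z_{k-1}$. Hence $T_A(g,\omega)$ has law $\mu_A(\cdot\,|\,\omega)$.

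Given two inputs $(g,\omega)$ and $(g',\omega')$, put $e_k=|z_k-z_k'|+|g-g'|$. Then $e_k\le(1+K_1)e_{k-1}$. This proves \eqref{e_joint}, and with it (iv), with $K=(1+K_1)^N$.

Finally, let $\nabla^2H\le\beta\Id$, where we may assume $\beta\ge1$. By \eqref{e_der}, also $\nabla^2\bar H_{A_k}\le\beta\Id$. For $\omega=\omega'$, the two bounds of Lemma~\ref{p_flow} give
\[
 e^{-2\beta}|g^{S_k}-g'^{S_k}|\le|x^{S_k}-x'^{S_k}|+K_1|z_{k-1}-z_{k-1}'|\le(1+K_1)|x^A-x'^A| .
\]
Therefore $|g-g'|\le\sqrt N e^{2\beta}(1+K_1)|x^A-x'^A|$. The image of $T_A(\cdot,\omega)$ is then closed. It has full $\mu_A$-measure, so it is the whole space.
\end{proof}

\subsection{Proof of Lemma~\ref{p_tilt} and Lemma~\ref{p_flow}}\label{s_lemmas}

We first show that \eqref{e_A2} survives integrating out spins. This step needs no mixing assumption, and it takes the place of \cite[Lemma 3.1]{Men13}.

\begin{lemma}\label{p_convex}
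Let $A$ be regular and $Q$ a block disjoint from $A$. If $\omega,\omega'\in(\R^n)^{\Lambda\setminus A}$ differ only in $Q$, and $u=\omega^Q-\omega'^Q$, then
\[
 \big(\nabla_Q\bar H_A(\omega)-\nabla_Q\bar H_A(\omega')\big)\cdot u\ge\delta|u|^2-b_*|u| .
\]
\end{lemma}

\begin{proof}
Let $X_t$ and $X_t'$ be stationary Langevin diffusions for $\mu_A(\cdot\,|\,\omega)$ and $\mu_A(\cdot\,|\,\omega')$, driven by the same Brownian motion. They do not explode, by \eqref{e_basic}. Extend them by $\omega$ and $\omega'$ outside $A$, and put $p(t)=[X_t-X_t']$. Then $p_Q=[u]$ is constant in time, and $p$ vanishes outside $A\cup Q$. The noise cancels in $X_t-X_t'$, so \eqref{e_basic} gives, for almost every $t$,
\[
 \dot p_A\le-\cM_{AA}\,p_A+\kappa_{AQ}\,p_Q+b\one .
\]
Here subscripts denote subvectors and submatrices. The matrices $e^{-t\cM_{AA}}$ have nonnegative entries and tend to zero, and $\cM_{AA}\one\ge\delta\one$. Hence
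\[
 \limsup_{t\to\infty}\E\,p_A(t)\le\cM_{AA}^{-1}\kappa_{AQ}\,p_Q+\frac b\delta\one .
\]
By \eqref{e_der} and stationarity, the left-hand side of the claim equals $\E(\nabla_QH(X_t)-\nabla_QH(X_t'))\cdot u$ for every $t$. By \eqref{e_basic} it is at least
\[
 p_Q\cdot\big(\cM_{QQ}\,p_Q-\kappa_{QA}\E\,p_A(t)-b\one\big).
\]
Letting $t\to\infty$ yields the lower bound
\[
 p_Q\cdot\big(\cM_{QQ}-\kappa_{QA}\cM_{AA}^{-1}\kappa_{AQ}\big)p_Q-b\Big(1+\frac{\bar\kappa}\delta\Big)\,p_Q\cdot\one .
\]
The first term is the minimum of $w\cdot\cM w$ over all $w$ supported in $A\cup Q$ with $w_Q=p_Q$. It is therefore at least $\delta|u|^2$. Since $p_Q\cdot\one\le\sqrt q\,|u|$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{p_tilt}]
Let $u$ and $v$ vanish on $A$ and have disjoint supports. Then \eqref{e_der}, \eqref{e_A1} and \eqref{e_DC} give
\begin{equation}\label{e_eff}
 |u\cdot\nabla^2\bar H_A\,v|\le[u]\cdot(\kappa+\Gamma)[v]+\eps|u||v| .
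\end{equation}
This proves $|\nabla_a\nabla_zV|\le C_0$.

Next let $u$ be supported in $S$. Put each block of $S$ into a random set $I$ independently with probability $\frac12$, and let $u_I$ be the part of $u$ on $I$. Then
\[
 \sum_{Q\ne Q'}u^Q\cdot\nabla_Q\nabla_{Q'}V\,u^{Q'}=4\,\E\big(u_I\cdot\nabla^2\bar H_A\,(u-u_I)\big).
\]
We apply \eqref{e_eff} inside the expectation and use $|u_I||u-u_I|\le\frac12|u|^2$. By \eqref{e_pave}, the absolute value of the left-hand side is at most
\[
 \sum_{Q\ne Q'}B_{QQ'}|u^Q||u^{Q'}|+2\eps|u|^2\le\Big(\frac{r_0}4+2\eps\Big)|u|^2\le\frac{r_0}2|u|^2 .
\]
The tilt in \eqref{e_tilt} does not change these mixed derivatives.

Now consider the conditional measure of $\nu^z_{t,y}$ on one block. By Lemma~\ref{p_convex}, its Hamiltonian satisfies the hypothesis of Lemma~\ref{p_weak} with parameters $\delta+t$ and $b_*$. So it satisfies the PI with constant $r(t)$. Lemma~\ref{p_HL} then gives the PI for $\nu^z_{t,y}$ with constant $r(t)-r_0/2$.
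\end{proof}

\begin{proof}[Proof of Lemma~\ref{p_flow}]
Let $X\sim\nu^z_{0,0}$ and $\xi\sim\gamma$ be independent. For $\theta\in[0,\frac\pi2)$ write $s=\sin\theta$ and $c=\cos\theta$, and put $Y_\theta=sX+c\,\xi$. Given $Y_\theta=w$, the law of $X$ is $\nu^z_{t,y}$ with $t=s^2/c^2$ and $y=sw/c^2$. Let $\bar a$ be its mean and $\Sigma$ its covariance matrix. Since $1+t=c^{-2}$, the PI gives
\[
 0\le\Sigma\le\chi(t)\Id=(c^2+C_1c^3)\Id .
\]
The law of $Y_\theta$ solves the continuity equation with velocity
\[
 v(\theta,w,z)=\E\big(cX-s\,\xi\,\big|\,Y_\theta=w\big)=\frac{\bar a-sw}c .
\]
Differentiating the mean gives
\begin{equation}\label{e_Dv}
 \nabla_wv=\frac s{c^3}(\Sigma-c^2\Id),\qquad\nabla_zv=-\frac1c\cov_{\nu^z_{t,y}}(a,\nabla_zV).
\end{equation}
Thus $\nabla_wv\le C_1\Id$ as a quadratic form. For any unit vector $e$, the function $e\cdot\nabla_zV$ is $C_0$-Lipschitz in $a$. Cauchy--Schwarz and the PI therefore give $|\nabla_zv|\le C_0\chi(t)/c\le(1+C_1)C_0$.

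On compact subintervals of $[0,\frac\pi2)$, the field $v$ is continuous and globally Lipschitz in $w$. So the flow
\[
 \partial_\theta F_\theta(g,z)=v(\theta,F_\theta(g,z),z),\qquad F_0(g,z)=g,
\]
is well defined, and $F_\theta(\cdot,z)_*\gamma$ is the law of $Y_\theta$ \cite[Proposition 8.1.8]{AGS08}. The distance $\Delta(\theta)=|F_\theta(g,z)-F_\theta(g',z')|$ satisfies
\[
 \dot\Delta\le C_1\Delta+(1+C_1)C_0|z-z'| .
\]
As $\theta<2$, Gr\"onwall's inequality gives $\Delta(\theta)\le K_1(|g-g'|+|z-z'|)$.

Furthermore,
\[
 \int|\partial_\theta F_\theta(g,z)|\,\gamma(dg)=\E|v(\theta,Y_\theta,z)|\le\E|X|+\E|\xi| .
\]
Hence $F_\theta(\cdot,z)$ converges in $L^1(\gamma)$ as $\theta\uparrow\frac\pi2$. By the uniform Lipschitz bound it converges at every point. The limit $T(\cdot,z)$ obeys the same bound and pushes $\gamma$ to the law of $X$.

If $\nabla_a^2V\le\beta\Id$, the Cram\'er--Rao inequality gives $\Sigma\ge(\beta+t)^{-1}\Id$. For $\beta\ge1$ we have $(\beta+t)^{-1}-c^2\ge-\beta c^4$, so $\nabla_wv\ge-\beta\Id$. Gr\"onwall's inequality now gives the lower bound.
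\end{proof}

\subsection{Proof of Corollary~\ref{p_quad} and Corollary~\ref{p_cons}}

\begin{proof}[Proof of Corollary~\ref{p_quad}]
Let $Q\subset A$ be a block. The marginal of $\mu_A$ on $Q$ has Hamiltonian $\bar H_{A\setminus Q}$. By Lemmas~\ref{p_convex} and~\ref{p_weak}, it satisfies the PI with constant $r_0$. Hence $\var_{\mu_A}(x_i)\le1/r_0$ for $i\in A$. If $u$ vanishes on $A$, then $u\cdot\nabla H$ equals $\sum_{k\in A}(Mu)_kx_k$ up to a term that does not depend on $x^A$, and $|(Mu)_k|\le(\kappa[u])_k$ for $k\in A$. So \eqref{e_DC} holds with $\eps=0$ and
\begin{equation}\label{e_Gamma}
 \Gamma=\kappa\,(G+r_0^{-1}\Id)\,\kappa .
\end{equation}
The row sums of $\Gamma$ are at most $\bar\kappa^2(\bar G+r_0^{-1})$, and Theorem~\ref{p_main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{p_cons}]
The map $T$ sends the $s/K$-neighborhood of $T^{-1}E$ into $E_s$, so (a) follows from Gaussian isoperimetry. Part (b) is the contraction principle of \cite[Theorem 1.7]{Mil18}. For (c), apply the Maurey--Pisier inequality \cite{Pis86}, which is (c) for $\mu=\gamma$ and $K=1$, to $f\circ T$. If $\xi\sim\gamma$ and $U$ is a matrix with $|U|\le K$, then $K\xi$ has the law of $U\xi$ plus an independent centered Gaussian. By Jensen's inequality we may therefore replace $\nabla T$ by $K\Id$.
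\end{proof}

\section{The finite-size criterion: proof of Theorem~\ref{p_fs}}\label{s_fs}

We combine Section~\ref{s_map} with an average over shifted partitions, an idea used in \cite{HM16}.

\begin{proof}[Proof of Theorem~\ref{p_fs}]
Apply the construction of Section~\ref{s_map} with $\Lambda'$ an $L$-cell. It shows that $\mu_A$ satisfies the PI with constant $\varrho=K^{-2}$ for every regular $A$ inside a cell. The point is that $\varrho$ does not depend on $L$. Put
\[
 \eta(L)=\sum_{k\in\Z^d}J(k)\min\Big\{1,\frac{d(|k|_\infty+\ell)}L\Big\}.
\]
By dominated convergence, $\eta(L)\to0$. Choose $L_0$ such that $\eta(L)\le\varrho/2$ for $L\ge L_0$.

Now let $A$ be any regular set, $\nu=\mu_A$, $f\in C_c^\infty$ and $p_i=\|\nabla_if\|_{L^2(\nu)}$. Shift the partition of $\Z^d$ into cubes of side $L$ by a vector in $\ell\Z^d$. The shifted partition cuts $A$ into regular sets, each contained in a cell. Using these sets as the factors in \eqref{e_off} and \eqref{e_diag}, we find
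\[
 \int(\cL f)^2d\nu\ge\varrho|p|^2-\sum_{i,j\text{ in different cubes}}J(i-j)\,p_ip_j .
\]
We average over the $(L/\ell)^d$ distinct shifts. Each coordinate direction separates $i$ from $j$ for at most a fraction $(|i-j|_\infty+\ell)/L$ of them. Therefore
\[
 \int(\cL f)^2d\nu\ge(\varrho-\eta(L))|p|^2\ge\frac\varrho2\int|\nabla f|^2d\nu .
\]
As in the proof of Lemma~\ref{p_HL}, this is the PI with constant $\varrho/2$. So (ii) holds, and Theorem~\ref{p_main} gives the other statements.
\end{proof}

\appendix

\section{The infinite-volume Gibbs measure: proof of Theorem~\ref{p_inf}}\label{s_inf}

When $\eps=0$, the construction of Section~\ref{s_map} can be controlled entry by entry. In this appendix, inequalities between matrices are meant entrywise.

\begin{proof}[Proof of Theorem~\ref{p_inf}]
Define $\Gamma$ on $\mathbb L$ by \eqref{e_Gamma}, and let $B$ be the off-diagonal part of $\kappa+\Gamma$. There is a partition of $\mathbb L$ into $N$ classes satisfying \eqref{e_pave}. To obtain it, take a pointwise subsequential limit of such partitions along an exhaustion by finite sets. We use this partition for all finite $A$. For finitely supported $\omega$, the map $T_A(g,\omega)$ is then defined by working in any finite $\Lambda$ that contains $A$ and the support of $\omega$.

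\emph{Step 1: the entrywise bound.} Let $B^\circ$ be the part of $B$ that connects sites of the same class, and let $R=\sum_{k\ge0}(B^\circ/r_0)^k$. This matrix is symmetric, $R\ge\Id$, and its row sums are at most $4/3$. By \eqref{e_eff}, the mixed second derivatives of $V$ in Lemma~\ref{p_tilt} are bounded by the entries of $B$. Lemma~\ref{p_prop} with $r=r(t)$ and $\tau\to\infty$ gives
\[
 |\cov_{\nu^z_{t,y}}(f,h)|\le\cD(f)\cdot(r(t)-B^\circ)^{-1}\cD(h).
\]
Since $r(t)\ge r_0$,
\[
 (r(t)-B^\circ)^{-1}\le r(t)^{-1}\Id+r_0\,r(t)^{-2}R,\qquad r(t)^{-1}\le c^2+C_1c^3 ,
\]
in the notation of the proof of Lemma~\ref{p_flow}. Inserting this into \eqref{e_Dv}, we find $C_2=C_2(\delta,b_*)$ such that
\[
 \partial_{w_i}v_i\le C_2R_{ii},\qquad|\partial_{w_j}v_i|\le C_2R_{ij}\ \ (j\ne i),\qquad|\partial_{z_j}v_i|\le C_2(RB)_{ij}.
\]
Hence $p=[F_\theta(g,z)-F_\theta(g',z')]$ satisfies $\dot p\le C_2Rp+C_2RB[z-z']$, where all vectors are extended by zero. It follows that each $T_k$ obeys
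\[
 [T_k(g,z)-T_k(g',z')]\le\cK_1\big([g-g']+[z-z']\big),
\]
with $\cK_1=e^{2C_2R}(\Id+2C_2RB)$. The recursion in the proof of Theorem~\ref{p_main} gives
\begin{equation}\label{e_entry}
 [T_A(g,\omega)-T_A(g',\omega')]\le\cK\big([g-g']+[\omega-\omega']\big),
\end{equation}
where $\cK=(\Id+\cK_1)^N$. This matrix does not depend on $A$, and its row and column sums are bounded.

\emph{Step 2: uniqueness.} Let $f$ be a bounded $1$-Lipschitz function of the spins in a finite set $I\subset A$. By \eqref{e_entry},
\[
 \Big|\int f\,d\mu_A(\cdot\,|\,\omega)-\int f\,d\mu_A(\cdot\,|\,0)\Big|\le\sum_{i\in I}\sum_{j\notin A}\cK_{ij}|\omega_j| .
\]
The measure $\mu_A(\cdot\,|\,\omega)$ depends continuously on the fields $\sum_{j\notin A}M_{ij}\omega_j$, $i\in A$. So the bound extends to every $\omega$ for which these sums converge absolutely. Integrate it against a tempered Gibbs measure $\mu$. The right-hand side then tends to zero as $A\uparrow\mathbb L$. Thus $\int f\,d\mu=\lim_A\int f\,d\mu_A(\cdot\,|\,0)$, which determines $\mu$.

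\emph{Step 3: existence.} Under $\mu_A(\cdot\,|\,0)$, choose $i\in A$ for which $\lambda^2=\E x_i^2$ is largest. Integration by parts gives $\E(x_i\partial_iH)=1$. By \eqref{e_basic} with $x'=0$ and Cauchy--Schwarz,
\[
 1\ge\delta\lambda^2-(b+|\psi_i'(0)|)\lambda .
\]
So the second moments are bounded uniformly in $A$. By \eqref{e_entry}, the coordinates of $T_A(0,0)$ are then uniformly bounded as well.

Along a suitable exhaustion, every coordinate of $T_A(g^A,0)$ converges for all finitely supported rational $g$. By \eqref{e_entry}, the convergence extends to all $g$ with $\sum_j\cK_{ij}|g_j|<\infty$ for every $i$, which is a set of full Gaussian measure. The limit $T$ satisfies the claimed estimate, and its law $\mu$ has bounded second moments.

The moment bound upgrades the convergence of each coordinate to convergence in $L^1$. For a fixed finite set $A_0$, the fields $\sum_{j\notin A_0}M_{ij}x_j$, $i\in A_0$, therefore converge in $L^1$ too. For $A\supset A_0$, the conditional law of $\mu_A(\cdot\,|\,0)$ on $A_0$ is $\mu_{A_0}$, which depends continuously on these fields. Testing against bounded continuous local functions, we see that this property passes to $\mu$. So $\mu$ is a tempered Gibbs measure.
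\end{proof}

\section{Two criteria for the Poincar\'e inequality}\label{s_PI}

Both lemmas below are known. We include the short proofs because we need the constants. The first is due to Helffer \cite{Hel99} and Ledoux \cite{Led01}.

\begin{lemma}\label{p_HL}
In the setting of Section~\ref{s_cov}, suppose that the conditional measures of $\nu$ on each $E_k$ satisfy the PI with constant $r$. Suppose also that, for some $\eta<r$ and all $x,u$,
\[
 \sum_{k\ne l}u_k\cdot\nabla_k\nabla_lV(x)\,u_l\ge-\eta|u|^2 .
\]
Then $\nu$ satisfies the PI with constant $r-\eta$.
\end{lemma}

\begin{proof}
Summing \eqref{e_off} and \eqref{e_diag} gives $\int(\cL f)^2d\nu\ge(r-\eta)\int|\nabla f|^2d\nu$ on $C_c^\infty$, and hence on the domain of $\cL$. So $-\cL$ has no spectrum in $(0,r-\eta)$. Its kernel consists of the constants.
\end{proof}

The second comes from reflection coupling, see \cite{CW97,Ebe16}.

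\begin{lemma}\label{p_weak}
Let $\phi$ be a smooth function on a Euclidean space such that
\[
 (\nabla\phi(a)-\nabla\phi(a'))\cdot(a-a')\ge m|a-a'|^2-b_0|a-a'|
\]
for all $a,a'$, where $m>0$ and $b_0\ge0$. Then $Z^{-1}e^{-\phi}da$ satisfies the PI with constant $m/\Theta(b_0/\sqrt m)$.
\end{lemma}

\begin{proof}
By scaling we may assume $m=1$. Write $\Theta=\Theta(b_0)$, and define $F$ on $[0,\infty)$ by $F(0)=0$ and
\[
 F'(\rho)=1+\frac{b_0}4\int_0^\infty e^{-w^2/8-w(\rho-b_0)/4}\,dw .
\]
Then $1\le F'\le F'(0)\le\Theta$. An integration by parts shows that
\[
 4F''(\rho)+(b_0-\rho)F'(\rho)=-\rho\le-F(\rho)/\Theta .
\]
Couple two solutions of $dX_t=-\nabla\phi(X_t)dt+\sqrt2\,d\mathsf B_t$ by reflection until they meet, and let them coincide afterwards. Before they meet, their distance satisfies $d\rho_t\le(b_0-\rho_t)dt+2\sqrt2\,d\mathsf B_t'$ for a real Brownian motion $\mathsf B'$. It\^o's formula gives $\E F(\rho_t)\le e^{-t/\Theta}F(\rho_0)$, and therefore $\E\rho_t\le\Theta e^{-t/\Theta}\rho_0$.

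Consequently $\var(P_tf)=O(e^{-2t/\Theta})$ for every bounded Lipschitz $f$. The spectral measure of such an $f$ with respect to $-\cL$ thus gives no mass to $(0,1/\Theta)$. These functions are dense in $L^2$, so the spectral gap is at least $1/\Theta$.
\end{proof}

\end{document}
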